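\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{\mathsf H}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\dfc}{def}
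\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\Var}{Var}

\title{Optimal Soundness and Structure for the Line-versus-Line Test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A table assigns a polynomial of degree at most $d$ to every line in $\FF_q^m$. The line-versus-line test checks that the entries of two random intersecting lines agree at their common point. The soundness problem asks how small the acceptance probability can be while still forcing a comparable fraction of the table to come from one polynomial. For the analogous test on planes, the threshold $O(d/q)$ is known. For lines, the best published threshold is $O((d/q)^{1/3})$.

We determine the optimal threshold for lines as a function of $d/q$, up to a constant factor. It is $(d/q)\log(q/d)$ over prime fields and $\sqrt{d/q}$ over arbitrary finite fields. Above the threshold, we show that a short list of polynomials explains almost every accepted pair. The proof uses the method of multiplicities, including an analogue of a vanishing lemma that Chao and Yu developed for the joints problem.
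\end{abstract}

\maketitle

\section{Introduction}

\subsection{The test over prime fields}
The line-versus-line problem asks when polynomials given on the lines of $\FF_q^m$ can be glued together, if all we know is that they agree at a small fraction of the intersections. Let $m\ge2$ and $1\le d<q$. A \emph{table of degree $d$} assigns to each affine line $\ell\subset\FF_q^m$ a polynomial $T_\ell$ on $\ell$ of degree at most $d$. The test picks a uniformly random point $\bx$ and two uniformly random distinct lines $\ell,\ell'$ through it. Put
\[
\acc(T)=\Pr[T_\ell(\bx)=T_{\ell'}(\bx)],\qquad \agr(T)=\max_g\,\Pr_\ell[T_\ell=g|_\ell],
\]
where $g$ ranges over the polynomials on $\FF_q^m$ of total degree at most $d$. There is an obvious way to pass the test with a prescribed probability.

\begin{example}\label{ex:mixture}
Fix $k$ polynomials of degree at most $d$, and give each line the restriction of one of them, chosen independently at random. The expected acceptance probability is at least $1/k$, and each polynomial is used on about a $1/k$ fraction of the lines.
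\end{example}

One would like to show that every table accepted with probability $\eps$ looks like this, and in particular that $\agr(T)=\Omega(\eps)$. The \emph{soundness threshold} is the value of $\eps$ above which this holds.

Tests on lines go back to Rubinfeld and Sudan \cite{RS96}, and they are a basic component of probabilistically checkable proofs. Their thresholds have been harder to find than those of tests on larger flats. For cubes, Bhangale, Dinur and Livni Navon \cite{BDN17} obtained $\mathrm{poly}(d)/\sqrt q$, and Minzer and Zheng \cite{MZ23} obtained $\mathrm{poly}(d)/q$. For the plane-versus-plane test of Raz and Safra \cite{RS97}, Bhangale and Richelson \cite{BR25} reached $O(d/q)$.

The bounds for lines that we know of pass through the line-versus-point test, by giving each point its most popular value. Arora and Sudan \cite{AS03} analyzed that test when $q$ is a large power of $d$. Harsha, Kumar, Saptharishi and Sudan \cite{HKSS24} obtained the threshold $(d/q)^c$ for a small $c>0$, and Kominers, Thaler and Zheng \cite{KTZ26} improved it to $O((d/q)^{1/3})$. Dao, Kominers, Thaler and Zheng \cite{DKTZ26} then showed that the cube root is optimal for the line-versus-point test.

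Our first result shows that over prime fields, the line-versus-line test is within a logarithm of the test on planes. Throughout, we write $\rho=d/q$.

\begin{theorem}\label{thm:prime}
There is an absolute constant $C$ with the following property. If $q$ is prime and $T$ is a table of degree $d$ on $\FF_q^m$ with $\acc(T)\ge C\rho\log(2/\rho)$, then $\agr(T)\ge\acc(T)/2$.
\end{theorem}

\subsection{Arbitrary finite fields}
Theorem~\ref{thm:prime} is a special case of a structural theorem that holds over every finite field. Let $p$ be the characteristic of $\FF_q$, and set
\[
\delta=\rho\log(2/\rho)+\min\{1/p,\sqrt\rho\}.
\]

\begin{theorem}\label{thm:structure}
For every $\eta\in(0,1)$ there is a constant $C_\eta$ with the following property. Let $T$ be a table of degree $d$ on $\FF_q^m$ with $\eps=\acc(T)\ge C_\eta\delta$. Then $\agr(T)\ge(1-\eta)\eps$. Moreover, there is a set $\cG$ of at most $C_\eta/\eps$ polynomials of degree at most $d$ such that
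\[
\Pr\big[\text{some }g\in\cG\text{ satisfies }T_\ell=g|_\ell\text{ and }T_{\ell'}=g|_{\ell'}\big]\ge(1-\eta)\eps .
\]
\end{theorem}

When $q$ is prime we have $1/p\le\rho$, so Theorem~\ref{thm:prime} follows. For every $q$ we have $\delta=O(\sqrt\rho)$. Neither term of $\delta$ can be dropped.

\begin{theorem}\label{thm:tight}
The following tables exist on $\FF_q^2$.
\begin{enumerate}[(a)]
\item For every large prime $q$, a table of degree $1$ with $\acc(T)=\Omega((\log q)/q)$ and $\agr(T)\le3/q$.
\item For every proper subfield $\FF_r\subset\FF_q$ and every $d$ with $q/r^2\le d<q/r$, a table of degree $d$ with $\acc(T)\ge1/(2r)$ and $\agr(T)\le2/r^2$.
\end{enumerate}
\end{theorem}

Thus the best threshold depending only on $\rho$ has order $\rho\log(2/\rho)$ over prime fields, and order $\sqrt\rho$ over all finite fields (take $d=q/r^2$). In particular, the threshold $O(d/q)$ for planes is false for lines. We do not know whether the logarithm is needed for each individual $d$; see Section~\ref{sec:discussion}.

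\subsection{Connection to the joints problem}
When $m=2$, the graphs of the entries $T_\ell$ are $q^2+q$ curves in $\FF_q^3$, and $\acc(T)$ counts their intersecting pairs. We want to show that many intersections force the curves onto surfaces $z=g(x,y)$. This resembles the joints problem and the incidence theorem of Guth and Katz \cite{GK10,GK15}, except that our curves may have degree proportional to $q$.

We take one ingredient from the sharp joints theorem of Chao and Yu \cite{CY23}. It is to keep track of the multiplicity of an auxiliary polynomial along the curves as well as at the points, and to let each control the other. A further point of resemblance is that a polynomial meeting very strong vanishing conditions should contain a high power of the hidden structure. In their extremal configuration, the model is a large power of the product of the hyperplanes \cite[Section 4.1]{CY23}. Our auxiliary polynomial has degree far larger than $q$, but we prove that it is divisible by a high power of a polynomial of small degree, and that this factor contains the curves we need.

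\subsection{Outline}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:plane} proves an incidence bound for $m=2$ in large characteristic, and Section~\ref{sec:small} proves a weaker one in every characteristic. Section~\ref{sec:structure} lifts these bounds to all dimensions and proves Theorem~\ref{thm:structure}. The constructions for Theorem~\ref{thm:tight} are in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are in base $2$, and implied constants are absolute unless they carry a subscript. Let $\KK$ be the algebraic closure of $\FF_q$. The \emph{weighted degree} $\wdeg$ on $\KK[x,y,z]$ gives the variables weights $1,1,d$. By comparison with the volume of a simplex, at least $\lambda^3/(6d)$ monomials have weighted degree less than $\lambda$.

Let $T$ be a table on $\FF_q^2$. The \emph{curve} $\gamma_\ell$ is the graph of $T_\ell$. The restriction of $G\in\KK[x,y,z]$ to $\gamma_\ell$ is a univariate polynomial of degree at most $\wdeg G$. We say that $G$ \emph{contains} $\gamma_\ell$ if this restriction is the zero polynomial. For $X\subseteq\FF_q^3$, an \emph{incidence} is a pair $(\xi,\gamma_\ell)$ with $\xi\in X\cap\gamma_\ell$. A set $\cG$ of bivariate polynomials \emph{explains} the incidence if $T_\ell=g|_\ell$ for some $g\in\cG$.

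\begin{definition}\label{def:admissible}
A pair $(\nu,\tau)$ of positive reals is \emph{admissible} if $\tau\ge\max\{\rho,\sqrt{\nu\rho}\}$ and the following holds. For every table of degree $d$ on $\FF_q^2$ and every $X\subseteq\FF_q^3$ with $|X|\le\nu q^2$, some set of at most $\tau q$ polynomials of degree at most $d$ explains all but $\tau q^3$ of the incidences.
\end{definition}

It does not matter whether these polynomials have coefficients in $\FF_q$ or in $\KK$. Indeed, applying an $\FF_q$-linear projection $\KK\to\FF_q$ to the coefficients preserves each identity $T_\ell=g|_\ell$. Note also that there are at most $2q^3$ incidences, so the empty set works when $\tau\ge2$.

\subsection{Multiplicities}
We write $\mult(G,\xi)$ for the least degree of a monomial in the expansion of $G$ at $\xi$. For nonzero $G=\sum_kG_k(x,y)z^k$ and $\bx\in\FF_q^2$, the multiplicity of $G$ along the vertical line over $\bx$ is
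\[
\beta_\bx(G)=\min_k\mult(G_k,\bx).
\]
The \emph{defect} of $G$ is
\[
\dfc(G)=q\wdeg G-\sum_{\bx\in\FF_q^2}\beta_\bx(G).
\]
The quantities $\wdeg$, $\beta_\bx$ and $\dfc$ are additive under products. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}, the multiplicities of a nonzero bivariate polynomial of degree $D$ at the points of $\FF_q^2$ sum to at most $qD$. Hence $\dfc(G)\ge0$, and a divisor of $G$ has defect at most $\dfc(G)$.

We also need a multiplicity along $\gamma_\ell$. Choose affine coordinates $(t,n)$ on $\FF_q^2$ with $\ell=\{n=0\}$, and put $\zeta=z-T_\ell(t)$. This change of variables preserves weighted degrees and both kinds of multiplicity above. Write $G=\sum_{i,k}G_{ik}(t)n^i\zeta^k$. For an integer $1\le a\le q$, define
\[
v_{\ell,a}(G)=\min\{qi+ak: G_{ik}\ne0\}.
\]
This is additive under products, and it is positive exactly when $G$ contains $\gamma_\ell$. Applying $\partial_z=\partial_\zeta$ lowers it by at most $a$. The operators $\partial_x,\partial_y$ are linear combinations of $\partial_n$ and $\partial_t-T_\ell'(t)\partial_\zeta$, so they lower it by at most $q$.

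The next statement is a form of B\'ezout's theorem. Resultants were used in a similar way by Polishchuk and Spielman \cite{PS94}.

\begin{proposition}\label{prop:bezout}
Let $F,G\in\KK[x,y,z]$ be coprime with $\deg_zF\ge1$, and put
\[
\Delta=\deg_zF\cdot\wdeg G+\deg_zG\cdot\wdeg F\le\frac2d\wdeg F\cdot\wdeg G .
\]
At most $\Delta$ curves are contained in both $F$ and $G$. Moreover, for any set of lines and any integers $1\le a_\ell\le q$,
\[
\sum_\ell\frac{v_{\ell,a_\ell}(F)\,v_{\ell,a_\ell}(G)}{a_\ell}\le q\Delta .
\]
\end{proposition}

\begin{proof}
The resultant $\Res_z(F,G)\in\KK[x,y]$ is nonzero, has degree at most $\Delta$, and lies in the ideal $(F,G)$. This gives the first statement. For the second, fix $\ell$, and write $a=a_\ell$ and $v=v_{\ell,a}$. It suffices to show that the resultant vanishes along $\ell$ to order at least $v(F)v(G)/(qa)$.

Let $E=\KK(t)$ and $M=E[[n,\zeta]]/(F,G)$, which is finite-dimensional over $E$. The substitution $n=n_1^q$, $\zeta=\zeta_1^a$ is a free extension of rank $qa$, after which $F$ and $G$ have multiplicities $v(F)$ and $v(G)$ at the origin. An intersection number is at least the product of the multiplicities \cite[Section 3.3]{Fulton}. Thus $qa\dim M\ge v(F)v(G)$.

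Let $k=\deg_zF+\deg_zG$. The order of the resultant along $\ell$ is the $E$-dimension of the cokernel of the Sylvester matrix over $E[[n]]$. This cokernel is generated by $1,\zeta,\dots,\zeta^{k-1}$ and maps naturally to $M$. One of $F,G$ is nonzero modulo $n$, so the same powers generate $M/nM$, and hence $M$ by Nakayama's lemma. The map is therefore onto, and the order is at least $\dim M$.
\end{proof}

\subsection{Random lines}

\begin{proposition}\label{prop:sampling}
\leavevmode
\begin{enumerate}[(a)]
\item Let $\varphi$ be a real function on an affine or projective space over $\FF_q$. Its average over a uniformly random line has variance at most $\Var(\varphi)/q$.
\item If a set contains a fraction $\alpha$ of the lines of $\FF_q^m$, then both lines of the test belong to it with probability at most $\alpha^2+\alpha/q$.
\item A nonzero polynomial of degree at most $d$ vanishes identically on at most a fraction $2d/q^2$ of the lines.
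\end{enumerate}
\end{proposition}

\begin{proof}
Two random distinct points of a random line form a uniform pair of distinct points. The values of $\varphi$ at such a pair have nonpositive covariance, which gives (a).

By (a), the operator that averages over a line has norm at most $q^{-1/2}$ on functions of mean zero, and so does its adjoint. Hence the fraction $\alpha(\bx)$ of the lines through $\bx$ that lie in the set satisfies $\EE\,\alpha(\bx)^2\le\alpha^2+\alpha/q$. This gives (b), since requiring the two lines to be distinct only lowers the probability.

For (c), reach the line by repeatedly passing to a random hyperplane. A $k$-flat has at least $q^k$ hyperplanes, and a nonzero polynomial vanishes identically on at most $d$ of them. Summing $d/q^k$ over $k\ge2$ gives the bound.
\end{proof}

The only result on low-degree testing that we use concerns acceptance probability close to $1$.

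\begin{theorem}[{Friedl--Sudan \cite{FS95}; see \cite[Theorem 1.2]{HKSS24}}]\label{thm:FS}
There is an absolute constant $C_0$ such that the following holds for $q>C_0d$. Let $f\colon\FF_q^m\to\FF_q$, and let $T$ be a table of degree $d$. Suppose that $f(\bx)\ne T_\ell(\bx)$ for at most a fraction $\theta$ of the pairs $\bx\in\ell$, where $0<\theta<0.01$. Then $f$ differs from some polynomial of degree at most $d$ on at most a fraction $4\theta$ of the points.
\end{theorem}

\section{Incidence bound in large characteristic}\label{sec:plane}

This section proves the main estimate of the paper.

\begin{proposition}\label{prop:large}
Suppose that $1/p\le\sqrt\rho$. For every $\nu>0$ there is an admissible pair $(\nu,\tau)$ with
\[
\tau=O\Big(\rho+\sqrt{\nu\rho}+\frac{1+\nu}{p}\Big).
\]
\end{proposition}

\subsection{Motivating idea}
Suppose that $|X|=\nu q^2$ and that every curve has $a$ points in $X$. Some polynomial of weighted degree about $(\nu\rho)^{1/3}q$ vanishes on $X$, and it contains all the curves if $a$ exceeds this degree. Asking for multiplicity $\mu$, as in \cite{GS99}, multiplies both the degree and the number of zeros by $\mu$. So multiplicities at the points alone do not improve the cube root.

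We therefore add the $q^2$ vertical lines to the configuration. Every curve meets $q$ of them. If we ask for multiplicity $B$ along each vertical line, then we may raise the degree by $Bq$ at no cost, because each curve gains $Bq$ zeros. Take weighted degree less than $Bq+q$, with $B$ a small multiple of $\mu$. There are about $\mu q^3/d$ such polynomials that are linearly independent, while $\mu$ further orders of vanishing on $X$ cost about $\mu^3\nu q^2$ conditions. We can therefore afford $\mu\approx(\nu\rho)^{-1/2}$. The resulting polynomial $Q$ contains every curve with $a\mu>q$, which means $a\gtrsim\sqrt{\nu\rho}\,q$.

The degree of $Q$ is too large to be used directly. However, if $a\mu$ is a few times $q$, then $Q$ vanishes along each curve to order about $\mu$ in the $z$-direction. A squarefree polynomial cannot do this for so many curves. So $Q$ has a factor $R$ with multiplicity about $\mu$, and $R$ will turn out to have weighted degree $O(q/\mu)$.

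\subsection{Main proof}
Fix a table on $\FF_q^2$ and a set $X\subseteq\FF_q^3$. The following vanishing lemma is the analogue of \cite[Lemma 3.3]{CY23}.

\begin{lemma}\label{lem:vanishing}
Let $G\ne0$, let $\ell$ be a line, and let $b_\bx\le\beta_\bx(G)$ for each $\bx\in\ell$. Suppose that
$\mult(G,(\bx,T_\ell(\bx)))\ge b_\bx+\mu$
for $a\ge1$ of the points $\bx\in\ell$. Then
\[
v_{\ell,a}(G)\ge a\mu-\Big(\wdeg G-\sum_{\bx\in\ell}b_\bx\Big).
\]
\end{lemma}

\begin{proof}
The coefficient $G_{ik}(t)$ vanishes to order at least $b_\bx-i$ at each $\bx\in\ell$, and to order at least $b_\bx+\mu-i-k$ at the $a$ given points. If it is nonzero, then
\[
\wdeg G\ge\deg G_{ik}\ge\sum_{\bx\in\ell}b_\bx+a\mu-(qi+ak).\qedhere
\]
\end{proof}

The proposition follows from two further lemmas. The first finds a surface of small degree, and the second studies the curves on it.

\begin{lemma}\label{lem:surface}
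Let $b$ be a positive integer and $\mu=8b$. Suppose that $\mu\le p$ and $100\mu^2d|X|\le q^3$. Then there is a nonzero $R\in\KK[x,y,z]$ with $\wdeg R\le\min\{q/2,q/b\}$ such that the curves not contained in $R$ have $O(q^3/b)$ incidences.
\end{lemma}

\begin{lemma}\label{lem:graphs}
Let $1\le\lambda<q$, and let $R\ne0$ satisfy $\wdeg R\le\lambda$. Let $\cG$ be the set of $g\in\KK[x,y]$ of degree at most $d$ such that $z-g$ divides $R$. Then $|\cG|\le\lambda$. Among the incidences of the curves contained in $R$, the number not explained by $\cG$ satisfies both of the bounds
\begin{enumerate}[(a)]
\item $O(\lambda q^2+\lambda|X|)$,
\item $O\big(\lambda q^2+(d+q/p)(|X|+q\lambda^2/d)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:large} assuming Lemmas~\ref{lem:surface} and~\ref{lem:graphs}]
Let $|X|\le\nu q^2$, and put $\tau_0=\rho+\sqrt{\nu\rho}+1/p$. We may assume that $\tau_0\le1/80$. Take $b=\lfloor1/(80\tau_0)\rfloor$. Then $\mu\le1/(10\tau_0)$, so Lemma~\ref{lem:surface} applies. Now use Lemma~\ref{lem:graphs}(b) with $\lambda=\min\{q/2,q/b\}=O(\tau_0q)$. We obtain $O(\tau_0q)$ polynomials that leave
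\[
O\big(\tau_0+(\rho+1/p)(\nu+\tau_0^2/\rho)\big)\,q^3
\]
incidences unexplained. Since $p^2\rho\ge1$, we have $\tau_0^2/\rho=O(1+\nu)$. Also $\nu\rho\le\tau_0^2\le\tau_0$. The bound is therefore $O(\tau_0+\nu/p)q^3$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:surface}}
\begin{proof}
\emph{Step 1: interpolation.} Put $B=b-1$, and consider the polynomials
\[
Q=\sum_{i=0}^{B}(x^q-x)^i(y^q-y)^{B-i}A_i(x,y,z),\qquad\wdeg A_i<q .
\]
Taking for $A_i$ a single monomial gives polynomials with distinct leading monomials. So this space has dimension at least $bq^3/(6d)$. Each nonzero member has $\beta_\bx(Q)\ge B$ for all $\bx$.

We ask for multiplicity at least $B+\mu$ at every point of $X$. As in the shaved boxes of \cite{CY23}, we omit the conditions that already follow from the multiplicity along a line. This leaves the Taylor coefficients with exponents in
\[
\{\alpha\in\mathbb Z_{\ge0}^3:\ \alpha_1+\alpha_2+\alpha_3<B+\mu,\ \ \alpha_1+\alpha_2\ge B\},
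\]
a set of size at most $\mu^2(B+\mu)\le2\mu^3$. By hypothesis, $2\mu^3|X|\le0.16\,bq^3/d<bq^3/(6d)$. Hence there is a nonzero solution $Q$. It satisfies
\begin{equation}\label{eq:Q}
\deg_zQ<q,\qquad\wdeg Q<bq,\qquad\dfc(Q)<q^2 .
\end{equation}
Let $a_\ell=|X\cap\gamma_\ell|$. If $a_\ell\ge1$, then Lemma~\ref{lem:vanishing} with $b_\bx=B$ gives
\begin{equation}\label{eq:vQ}
v_{\ell,a_\ell}(Q)\ge a_\ell\mu-q .
\end{equation}

Factor $Q=Q_0Q_1Q_2$ over $\KK$. Here $Q_0\in\KK[x,y]$, the irreducible factors $F$ of $Q_1$ involve $z$ but have $\partial_zF=0$, and those of $Q_2$ have $\partial_zF\ne0$.

\smallskip
\emph{Step 2: the curves contained in $Q_1$ have $O(q^3/b)$ incidences.} Assume that $Q_1$ is not constant. (By \eqref{eq:Q}, this cannot happen when $q$ is prime.) Let $G\in\KK[x,y,z^p]$ be the product of its distinct irreducible factors. Call a point $\xi\in X$ over $\bx$ \emph{heavy} if $\mult(G,\xi)\ge\beta_\bx(G)+\mu$, and \emph{light} otherwise.

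We start with the light points. Since $\dfc(Q)\ge0$, the nonnegative numbers $\beta_\bx(Q)-B$ sum to at most $q^2$. So at most $q^2/\mu$ points $\bx$ have $\beta_\bx(Q)\ge B+\mu$, and at most $(q+1)q^2/\mu$ incidences lie over them. Let $\xi$ be a light point over any other $\bx$. Then $\mult(G,\xi)\le3\mu$. The lowest homogeneous part of $G$ at $\xi$ has degree less than $\mu\le p$ in the vertical variable, so it does not involve that variable. It is thus a binary form, and it vanishes at the direction of $\ell$ whenever $G$ contains a curve $\gamma_\ell$ through $\xi$. Hence there are at most $3\mu$ such curves. These points contribute at most $3\mu|X|=O(q^3/b)$ incidences.

For the heavy points, put $D_\ell=\wdeg G-\sum_{\bx\in\ell}\beta_\bx(G)$. Since $G$ has no factor in $\KK[x,y]$, one of its coefficients with respect to $z$ is not identically zero on $\ell$. Thus $D_\ell\ge0$. Moreover,
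\[
\sum_\ell D_\ell=(q+1)\dfc(G)\le(q+1)q^2.
\]
Let $h_\ell$ be the number of heavy points on $\gamma_\ell$. The lines with $h_\ell\mu\le2(D_\ell+q)$ have $\sum h_\ell=O(q^3/\mu)$.

An irreducible polynomial over $\KK$ is not a $p$th power, so no irreducible factor of $G$ is killed by both $\partial_x$ and $\partial_y$. Hence $G'=\partial_xG+c\,\partial_yG$ is coprime to $G$ for a generic $c\in\KK$. For each remaining line, Lemma~\ref{lem:vanishing} shows that both $v_{\ell,h_\ell}(G)$ and $v_{\ell,h_\ell}(G')$ are at least $h_\ell\mu-D_\ell-q\ge h_\ell\mu/2$. Proposition~\ref{prop:bezout} and \eqref{eq:Q} give $\sum h_\ell\mu^2/4\le2bq^3$ over these lines. So they too have $\sum h_\ell=O(q^3/b)$.

\smallskip
\emph{Step 3: extracting a high power.} Let $R_j$ be the product of the distinct irreducible factors of $Q_2$ that have multiplicity at least $j$. Then $Q_2=\prod_jR_j$ up to a scalar. We take $R=R_{2b}$, so that $R^{2b}$ divides $Q$.

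Consider the curves with $a_\ell\ge1$ that are contained in neither $Q_1$ nor $R$, and write $v_\ell=v_{\ell,a_\ell}$. Those with $a_\ell\mu<4q$ have $O(q^3/b)$ incidences. Next, $v_\ell(Q_0)$ is $q$ times the order of $Q_0$ along $\ell$, so $\sum_\ell v_\ell(Q_0)\le bq^2$. Hence the curves with $v_\ell(Q_0)>a_\ell\mu/4$ have at most $q^2\le q^3/b$ incidences.

For every other curve under consideration, \eqref{eq:vQ} gives $\sum_jv_\ell(R_j)\ge a_\ell\mu/2=4ba_\ell$. The terms with $j\ge2b$ are zero. Therefore the numbers $e_{\ell j}=\max\{v_\ell(R_j)-a_\ell,0\}$ satisfy
\[
\sum_je_{\ell j}\ge2ba_\ell .
\]
If $R_j$ is not constant, then it is coprime to $\partial_zR_j$, and both $v_\ell(R_j)$ and $v_\ell(\partial_zR_j)$ are at least $e_{\ell j}$. By Proposition~\ref{prop:bezout},
\[
\sum_\ell e_{\ell j}^2/a_\ell\le2q\deg_zR_j\cdot\wdeg R_j .
\]
The triangle inequality, followed by the Cauchy--Schwarz inequality and \eqref{eq:Q}, yields
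\[
2b\Big(\sum_\ell a_\ell\Big)^{1/2}\le\sum_j\Big(\sum_\ell e_{\ell j}^2/a_\ell\Big)^{1/2}\le\big(2q\deg_zQ\cdot\wdeg Q\big)^{1/2}\le(2bq^3)^{1/2}.
\]
These curves thus have at most $q^3/b$ incidences. Together with Step 2, this proves the required bound for the curves not contained in $R$.

\smallskip
\emph{Step 4: the degree of $R$.} Let $\lambda=\wdeg R$. Since $R^{2b}$ divides $Q$, \eqref{eq:Q} gives $\lambda\le q/2$ and $\dfc(R)\le q^2/(2b)$. The coefficients of $R$ with respect to $z$ have no common factor. So two generic linear combinations of them are coprime. Both have degree at most $\lambda$, and multiplicity at least $\beta_\bx(R)$ at each $\bx$. By B\'ezout's theorem in the plane, $\sum_\bx\beta_\bx(R)\le\sum_\bx\beta_\bx(R)^2\le\lambda^2$. Hence
\[
q\lambda\le\lambda^2+\frac{q^2}{2b}\le\frac{q\lambda}2+\frac{q^2}{2b},
\]
and so $\lambda\le q/b$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:graphs}}
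Part (a) is the power series argument on a pencil of lines from \cite{AS03,HKSS24}. Part (b) is a version of the flat point argument of \cite{GK10}, in which each flat point is counted with high multiplicity.

\begin{proof}
Clearly $|\cG|\le\deg_zR\le\lambda$. The factors of $R$ in $\KK[x,y]$ contain at most $\lambda$ curves, which have at most $\lambda q$ incidences. We may therefore assume that $R$ is nonconstant and squarefree, and that all its irreducible factors involve $z$.

A generic linear combination $R'$ of the partial derivatives of $R$ is coprime to $R$. By Proposition~\ref{prop:bezout}, at most $2\lambda^2$ curves are contained in both. On every other curve in $R$, the polynomial $R'$ has at most $\lambda$ zeros. After discarding $O(\lambda q^2)$ incidences, we need only consider smooth points $\xi=(x_0,y_0,z_0)$ of $R$.

Such a point lies on a unique irreducible factor $F$, which contains every curve of $R$ through $\xi$. If $F$ is a scalar multiple of $z-g$ with $g\in\cG$, then these incidences are explained. Call $F$ \emph{exceptional} otherwise. If $\partial_zF(\xi)=0$, then the tangent plane is vertical, and at most one curve of $F$ passes through $\xi$. This accounts for at most $|X|$ incidences.

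From now on, suppose that $F$ is exceptional and $\partial_zF(\xi)\ne0$. There is a unique power series $\phi\in\KK[[U,V]]$ with constant term $z_0$ and
\[
F(x_0+U,y_0+V,\phi)=0.
\]
Let $\phi_j$ be its homogeneous part of degree $j$. We make two observations.
\begin{enumerate}[(i)]
\item If $k$ curves of $F$ pass through $\xi$, then $\phi_j=0$ for $d<j<k$. Indeed, by uniqueness, $\phi$ restricts to $T_\ell$ on each of the $k$ lines. So the binary form $\phi_j$ vanishes in $k$ directions.
\item Some $j$ with $d<j\le\lambda$ has $\phi_j\ne0$. Otherwise, put $g=\phi_0+\dots+\phi_d$. Then $F(x_0+U,y_0+V,g)$ has degree at most $\lambda$ and vanishes to order greater than $\lambda$. So it is zero, and $F$ is not exceptional.
\end{enumerate}
It follows that at most $\lambda$ curves of $F$ pass through $\xi$. This proves (a).

For (b), we need a formula for the Hasse derivatives of $\phi$, which are defined by
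\[
\phi(U+U',V+V')=\sum_\alpha(\Hs^\alpha\phi)\,U'^{\alpha_1}V'^{\alpha_2}.
\]
Let $\lambda_F=\wdeg F$. We claim that for $|\alpha|\ge1$ there is a polynomial $N_\alpha$, independent of $\xi$, with
\begin{equation}\label{eq:N}
\wdeg N_\alpha\le(2|\alpha|-1)\lambda_F,\qquad
\Hs^\alpha\phi=\frac{N_\alpha}{(\partial_zF)^{2|\alpha|-1}}(x_0+U,y_0+V,\phi).
\end{equation}
To see this, let $F_{ijk}$ be the Taylor coefficients of $F$ at a variable point $(x,y,z)$ of the surface, and put $c=F_{001}$. After division by $c^2$, the equation $F(x+c^2u,y+c^2v,z+cw)=0$ becomes
\[
w=-\sum_{(i,j,k)\ne(0,0,0),(0,0,1)}F_{ijk}\,c^{2i+2j+k-2}\,u^iv^jw^k .
\]
The coefficient of $u^iv^jw^k$ has weighted degree at most $(2i+2j+k-1)\lambda_F$. Solving recursively for $w$, we find that its coefficient $N_\alpha$ at $u^{\alpha_1}v^{\alpha_2}$ is a polynomial of weighted degree at most $(2|\alpha|-1)\lambda_F$. Evaluating at the point $(x_0+U,y_0+V,\phi)$ gives \eqref{eq:N}.

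Since $F$ is irreducible, $\Hs^\alpha\phi=0$ exactly when $F$ divides $N_\alpha$. This condition does not depend on $\xi$. Choose $\alpha$ with $\Hs^\alpha\phi\ne0$ and with $e=|\alpha|>d$ as small as possible. By (ii), such an $\alpha$ exists and $e\le\lambda<q$. We show that
\begin{equation}\label{eq:e}
e\le d+q/p,
\end{equation}
by the usual argument for order sequences \cite{SV86}. Say $\alpha_1>0$, and let $p^i$ be the largest power of $p$ dividing $\alpha_1$. Then $p^i\le q/p$. For $\alpha'=\alpha-(p^i,0)$ we have $\Hs^{(p^i,0)}\Hs^{\alpha'}\phi=\binom{\alpha_1}{p^i}\Hs^\alpha\phi$, which is nonzero by Lucas's theorem. Minimality gives $|\alpha'|\le d$, and \eqref{eq:e} follows.

Call $\xi$ \emph{crowded} if at least $2e$ curves of $F$ pass through it. Over all exceptional factors, the points that are not crowded give at most $2(d+q/p)|X|$ incidences. At a crowded point, (i) shows that $\phi_j=0$ for $d<j<2e$. Since $e>d$, the series $\Hs^\alpha\phi$ then vanishes to order at least $e$. By \eqref{eq:N}, so does the restriction of $N_\alpha$ to any curve of $F$ through $\xi$.

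That restriction has degree at most $2e\lambda_F$. Hence a curve of $F$ has at most $2\lambda$ crowded points unless it is contained in $N_\alpha$. By Proposition~\ref{prop:bezout}, at most $4e\lambda_F^2/d$ curves are contained in both $F$ and $N_\alpha$. Each of them has at most $q$ incidences. Summing over $F$, and using \eqref{eq:e} and $\sum_F\lambda_F^2\le\lambda^2$, we get (b).
\end{proof}

\section{Incidence bound in every characteristic}\label{sec:small}

When $p$ is small, we find the surface without multiplicities. For $\nu\le1$, direct interpolation gives a cube root, as in the bound of \cite{KTZ26}. For $\nu>1$, we use the degree reduction of Guth and Katz \cite{GK10,GK15}.

\begin{proposition}\label{prop:small}
For every $q$ and every $\nu>0$, there is an admissible pair $(\nu,\tau)$ with
\[
\tau=O\big(\rho+\rho^{1/3}(\nu^{1/3}+\nu^{2/3})\big).
\]
\end{proposition}

\begin{proof}
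Let $\tau_0=\rho+\rho^{1/3}(\nu^{1/3}+\nu^{2/3})$, and note that $\tau_0\ge\sqrt{\nu\rho}$. We may assume that $\tau_0\le1/3$ and $1\le|X|\le\nu q^2$.

If $\nu\le1$, take $\lambda=2(\nu\rho)^{1/3}q$. Then $1\le\lambda<q$ and $\lambda^3/(6d)>|X|$. So some nonzero $R$ with $\wdeg R<\lambda$ vanishes on $X$. A curve not contained in $R$ has fewer than $\lambda$ incidences, and Lemma~\ref{lem:graphs}(a) finishes this case.

If $\nu>1$, take $\lambda=(\rho/\nu)^{1/3}q$. Then $\nu\lambda\le\tau_0q$. Also $\nu\le\rho^{-1/2}$, so $1\le\lambda<q$. Delete from $X$ the points that lie on fewer than $\lambda+1$ curves. This loses $O(\nu\lambda q^2)$ incidences. Select each curve independently with probability $1/(100\nu\lambda)$. The expected number of selected curves is at most $q^2/(50\nu\lambda)=\lambda^2/(50d)$.

Consider a curve with $a$ points in $X$. Each of these points lies on another selected curve with probability at least $1/(200\nu)$. These events are independent, because two curves share at most one point. Call the curve \emph{missed} if fewer than $\lambda$ of the events occur. If $a\ge400\nu\lambda$, then by Chebyshev's inequality it is missed with probability at most $800\nu/a$. The missed curves therefore have $O(\nu\lambda q^2)$ incidences in expectation.

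By Markov's inequality, some outcome selects at most $\lambda^2/(20d)$ curves and has $O(\nu\lambda q^2)$ incidences on missed curves. For a polynomial of weighted degree less than $\lambda$, containing a curve amounts to at most $2\lambda$ linear conditions. So some nonzero $R$ with $\wdeg R<\lambda$ contains all selected curves. It then contains every curve that is not missed. Lemma~\ref{lem:graphs}(a) leaves $O(\nu\lambda q^2)=O(\tau_0q^3)$ incidences unexplained.
\end{proof}

\section{Structural theorem}\label{sec:structure}

\subsection{Motivating idea}
Fix a table $T$ on $\FF_q^m$. For $\xi=(\bx,z)\in\FF_q^{m+1}$, let $w(\xi)$ be the fraction of the lines $\ell$ through $\bx$ with $T_\ell(\bx)=z$. Up to an error of $1/q$, the acceptance probability is $q^{-m}\sum_\xi w(\xi)^2$. We split the points into dyadic classes according to $w$ and treat each class separately. This is the source of the logarithm.

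Within a class $X$, the planar bounds give a list of polynomials on each plane. To choose compatible members of these lists, we fix one point $\xi\in X$ and keep the polynomials whose graphs pass through it. The use of a single point as advice comes from \cite{AS03,STV01,HKSS24}. We need a version that loses only a constant factor and allows $X$ to have many points over the same $\bx$.

\subsection{Main proof}
Call $X\subseteq\FF_q^{m+1}$ \emph{balanced} if there is an $\omega\le1$ with $\omega/2<w(\xi)\le\omega$ for all $\xi\in X$. For a uniformly random pair $\bx\in\ell$, put
\[
\hit(X)=\Pr[(\bx,T_\ell(\bx))\in X]=q^{-m}\sum_{\xi\in X}w(\xi).
\]
Let $K=\max\{10^5,C_0\}$.

\begin{lemma}\label{lem:lift}
Let $(\nu,\tau)$ be admissible, and let $X$ be balanced with $|X|\le\nu q^m$ and $\hit(X)\ge K^2\tau$. Then the graph of some polynomial of degree at most $d$ contains at least $\tau q^m$ points of $X$.
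\end{lemma}

We prove the lemma in Section~\ref{sec:lift}, after drawing its consequences.

\begin{corollary}\label{cor:labels}
Let $(\nu,\tau)$ be admissible, and let $X$ be balanced with $|X|\le\nu q^m$. One can label some of the points $\xi\in X$ with polynomials $g_\xi$ of degree at most $d$, using at most $\sqrt{\nu/\rho}$ different labels, so that the following holds. For a random pair $\bx\in\ell$ and $\xi=(\bx,T_\ell(\bx))$,
\[
\Pr[\xi\in X,\text{ and $\xi$ is unlabeled or }T_\ell\ne g_\xi|_\ell]=O(\tau).
\]
\end{corollary}

\begin{proof}
As long as the set of unlabeled points has hitting probability at least $K^2\tau$, apply Lemma~\ref{lem:lift} to it, and label the unlabeled points on the resulting graph. This uses at most $\nu/\tau\le\sqrt{\nu/\rho}$ labels. If $T_\ell\ne g|_\ell$, then the two agree on at most a fraction $\rho$ of $\ell$. So the probability in question is at most $K^2\tau+\nu\rho/\tau\le(K^2+1)\tau$.
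\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure} assuming Lemma~\ref{lem:lift}]
Put $\kappa=\eta/10$. We take $C_\eta$ large, so that in particular $\kappa\eps\ge\rho\ge1/q$. Let $\omega$ range over the numbers $1,\frac12,\frac14,\dots$ that are at least $\kappa\eps$. There are at most $\log(2/\rho)$ of them. Define
\[
X_\omega=\{\xi:\omega/2<w(\xi)\le\omega\},\qquad\nu_\omega=|X_\omega|/q^m,
\]
and ignore the empty classes. Since $q^{-m}\sum w(\xi)=1$ and $q^{-m}\sum w(\xi)^2\le\eps+1/q\le2\eps$, we have
\begin{equation}\label{eq:moments}
\sum_\omega\nu_\omega\omega\le2,\qquad\sum_\omega\nu_\omega\omega^2\le8\eps .
\end{equation}

If $1/p\le\sqrt\rho$, take admissible pairs $(\nu_\omega,\tau_\omega)$ from Proposition~\ref{prop:large}. By \eqref{eq:moments} and the Cauchy--Schwarz inequality,
\[
\sum_\omega\omega\tau_\omega=O\Big(\rho+\sqrt{\eps\rho\log(2/\rho)}+1/p\Big).
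\]
Otherwise take them from Proposition~\ref{prop:small}. Using $\nu_\omega\le8\eps/\omega^2$ and summing two geometric series, we get
\[
\sum_\omega\omega\tau_\omega=O\Big(\rho+\rho^{1/3}\sum_\omega\big(\eps^{1/3}\omega^{1/3}+\eps^{2/3}\omega^{-1/3}\big)\Big)=O_\eta\big(\rho+(\rho\eps)^{1/3}\big).
\]
In both cases, the hypothesis $\eps\ge C_\eta\delta$ makes the sum an arbitrarily small multiple of $\eps$ when $C_\eta$ is large.

Apply Corollary~\ref{cor:labels} to each $X_\omega$, and let $\cG_0$ be the set of all labels. Call a test pair \emph{explained} if both entries are restrictions of one member of $\cG_0$. Given $\bx$ and one of the two lines, with corresponding point $\xi$, the test accepts with probability at most $w(\xi)$. Hence the points outside all classes contribute at most $\kappa\eps$ to $\acc(T)$. If an unexplained pair is accepted at a point of $X_\omega$, then one of its two lines falls in the event of Corollary~\ref{cor:labels}. This has probability $O(\omega\tau_\omega)$. So the test pair is explained with probability at least $(1-2\kappa)\eps$.

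Let $\alpha_g=\Pr_\ell[T_\ell=g|_\ell]$. By \eqref{eq:moments},
\[
|\cG_0|\le\sum_\omega\frac{\sqrt{8\eps/\rho}}{\omega}=O_\eta\big((\eps\rho)^{-1/2}\big).
\]
Inclusion--exclusion and Proposition~\ref{prop:sampling}(c) then give
\[
\sum_{g\in\cG_0}\alpha_g\le1+|\cG_0|^2\frac d{q^2}=1+O_\eta\Big(\frac1{\eps q}\Big)\le1+\kappa .
\]
By Proposition~\ref{prop:sampling}(b),
\[
(1-2\kappa)\eps\le\sum_{g\in\cG_0}\alpha_g(\alpha_g+1/q)\le(1+\kappa)(\agr(T)+\kappa\eps).
\]
Thus $\agr(T)\ge(1-4\kappa)\eps$.

Finally, let $\cG$ consist of the $g\in\cG_0$ with $\alpha_g\ge\kappa\eps$. Then $|\cG|\le2/(\kappa\eps)$. The other members of $\cG_0$ explain the test pair with probability at most $2\kappa\eps(1+\kappa)\le4\kappa\eps$. So $\cG$ has the required property.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lift}}\label{sec:lift}
\begin{proof}
Write $|X|=\theta q^m$ and $\sigma=K\tau$. The hypotheses give $\theta\omega\ge\hit(X)\ge K\sigma$. In particular, $\rho\le\tau\le K^{-2}$ and $\nu\ge1/q$. Since $\nu\le\tau^2/\rho\le\tau q$, we also have
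\begin{equation}\label{eq:omega}
\omega\ge K^2\tau/\nu\ge K^2/q,\qquad 2/\omega\le\nu q .
\end{equation}

Let $\xi=(\bx,z)\in X$. A \emph{candidate} for $\xi$ on a line $\ell\ni\bx$ is a polynomial on $\ell$ of degree at most $d$ whose graph passes through $\xi$ and contains at least $\sigma q$ points of $X$. The pair $(\xi,\ell)$ is \emph{ambiguous} if there are two different candidates. For a plane $\pi\ni\bx$, the pair $(\xi,\pi)$ is \emph{good} if some polynomial on $\pi$ of degree at most $d$ restricts to a candidate on at least a fraction $0.999$ of the lines of $\pi$ through $\bx$. It is \emph{bad} otherwise.

\smallskip
\emph{Step 1: few pairs are ambiguous.} Let $n_\ell$ be the number of points of $X$ over $\ell$, and put $a=\lceil\sigma q\rceil$. Suppose that $L\ge1$ polynomials on $\ell$ each pass through at least $a$ of these points. Choose exactly $a$ points for each. Two graphs share at most $d$ points, so the Cauchy--Schwarz inequality gives $(La)^2/n_\ell\le La+L^2d$. If $a^2\ge2dn_\ell$, it follows that $L\le2n_\ell/a$. Then at most $\binom L2d\le2dn_\ell^2/a^2$ points are ambiguous on $\ell$. If $a^2<2dn_\ell$, the same bound is trivial.

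At most $2/\omega\le\nu q$ points of $X$ lie over any one $\bx$. By Proposition~\ref{prop:sampling}(a), $\EE\,n_\ell^2\le2\theta\nu q^2$, while $\EE\,n_\ell=\theta q$. So the fraction of ambiguous pairs is at most $4\nu\rho/\sigma^2\le4/K^2$.

\smallskip
\emph{Step 2: few pairs are bad.} For each plane $\pi$, split the points of $X$ over $\pi$ into as few sets of size at most $\nu q^2$ as possible. On average over $\pi$, at most three sets are needed. Apply Definition~\ref{def:admissible} to each set, and let $\cG_\pi$ be the union of the resulting lists. Then $\EE|\cG_\pi|\le3\tau q$. Now choose $\bx\in\ell\subset\pi$ uniformly, and put $\xi=(\bx,T_\ell(\bx))$. With probability at most $3\tau$, we have $\xi\in X$ while $T_\ell$ is not the restriction of a member of $\cG_\pi$.

For $g\in\cG_\pi$, let $S_g=\{\bx\in\pi:(\bx,g(\bx))\in X\}$. Call a line of $\pi$ \emph{poor} if it has fewer than $\sigma q$ points of $S_g$. Let $B_g$ be the set of points of $S_g$ that lie on more than $(q+1)/1000$ poor lines. We claim that $|B_g|\le2\sigma q^2$. This is clear if $|S_g|\le2\sigma q^2$. Otherwise, by Proposition~\ref{prop:sampling}(a) and Chebyshev's inequality, at most a fraction $2/(\sigma q)$ of the lines are poor. They have at most $2(q^2+q)$ incidences with $S_g$, so $|B_g|\le2000q\le2\sigma q^2$.

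Bounding the largest deviation by the square root of the sum of the squared deviations, we get from Proposition~\ref{prop:sampling}(a) that
\[
\EE_{\ell\subset\pi}\max_{g\in\cG_\pi}\frac{|B_g\cap\ell|}q\le2\sigma+\Big(\frac{2\sigma|\cG_\pi|}q\Big)^{1/2}.
\]
For each line of $\pi$, fix one $g\in\cG_\pi$ with $T_\ell=g|_\ell$, if there is one. If $\xi\in X$ and $\bx\notin B_g$, then $g$ shows that $(\xi,\pi)$ is good. Therefore
\begin{equation}\label{eq:bad}
\Pr[\xi\in X\text{ and }(\xi,\pi)\text{ is bad}]\le3\tau+2\sigma+\sqrt{6\sigma\tau}\le3\sigma .
\end{equation}

Now choose $\xi=(\bx,z)$ uniformly from $X$, and $\pi$ uniformly through $\bx$. Let $w_\pi(\xi)$ be the fraction of the lines $\ell\subset\pi$ through $\bx$ with $T_\ell(\bx)=z$. Apply Proposition~\ref{prop:sampling}(a) in the projective space of directions at $\bx$. Together with \eqref{eq:omega}, it gives
\[
\Pr[w_\pi(\xi)<w(\xi)/2]\le8/(q\omega)\le8/K^2.
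\]
The left side of \eqref{eq:bad} equals $\theta\,\EE[w_\pi(\xi)\mathbf 1_{\mathrm{bad}}]$, and $w(\xi)/2\ge\omega/4$. Hence $(\xi,\pi)$ is bad with probability at most
\[
\frac{12\sigma}{\theta\omega}+\frac8{K^2}\le\frac{12}K+\frac8{K^2}.
\]

\smallskip
\emph{Step 3: gluing.} By Steps 1 and 2, there is a point $\xi=(\bx,z)\in X$ for which the fraction of ambiguous lines and the fraction of bad planes sum to at most $0.001$. For each good plane $\pi$, fix a polynomial $g_\pi$ as in the definition. Define $f\colon\FF_q^m\to\FF_q$ to be the candidate on each line through $\bx$ that has exactly one, and arbitrarily elsewhere. This is consistent, because all candidates take the value $z$ at $\bx$. For random $\ell\subset\pi$ through $\bx$, with probability at least $0.998$ the plane is good and $g_\pi|_\ell=f|_\ell$ is the unique candidate.

Form a new table as follows. If a line $\ell'$ avoids $\bx$ and spans a good plane $\pi$ with it, assign it $g_\pi|_{\ell'}$. Assign zero to all other lines. Consider a random pair $\by\in\ell'$. The line $\ell'$ contains $\bx$ with probability at most $1/q$. If it does not, then the line through $\bx,\by$ and the plane through $\bx,\ell'$ form a uniform flag at $\bx$. So the new table disagrees with $f$ with probability at most $0.003$. By Theorem~\ref{thm:FS}, some polynomial $g$ of degree at most $d$ differs from $f$ on at most a fraction $0.012$ of the points.

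If a line through $\bx$ has a unique candidate and this candidate is not $g|_\ell$, then $f\ne g$ on at least half of $\ell\setminus\{\bx\}$. This happens for at most a fraction $0.025$ of the lines through $\bx$. Thus $g|_\ell$ is a candidate for at least a fraction $0.97$ of them. The graph of $g$ therefore contains at least $0.97q^{m-1}(\sigma q-1)\ge\tau q^m$ points of $X$.
\end{proof}

\section{Tight examples}\label{sec:examples}

In this section $m=2$. We describe the entry of each line $y=sx+c$, and we give the $q$ remaining lines the entry $0$.

\subsection{Prime fields}
The first table is modeled on the grid examples in \cite{GK15}.

\begin{proof}[Proof of Theorem~\ref{thm:tight}(a)]
Let $n=\lfloor\sqrt q\rfloor$. Write each $s\in\{0,\dots,q-1\}$ as $s=s_0+ns_1$, with $0\le s_0<n$ and $0\le s_1\le n+2$. Give the line $y=sx+c$ the entry $s_0x+c_0$.

A polynomial $\alpha x+\beta y+\gamma$ matches this entry only if
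\[
(1-\beta)s_0-\beta ns_1=\alpha,\qquad(1-\beta)c_0-\beta nc_1=\gamma .
\]
The coefficients $1-\beta$ and $\beta n$ are not both zero, so each equation has at most $n+3$ solutions. Thus at most $(n+3)^2+q\le3q$ lines match, and $\agr(T)\le3/q$.

Now take $s,c$ with all four digits less than $n/2$. Choose coprime positive integers $v,v'$ and positive integers $u_0,u_1\le n/(2\max\{v,v'\})$, and put $u=u_0+nu_1$. No carries occur in $s+vu$ or in $c+v'u$. The lines with parameters $(s,c)$ and $(s+vu,c+v'u)$ meet where $vx+v'=0$. Their entries differ by $u_0(vx+v')$, so the pair is accepted. Different choices give different pairs. With $\varphi$ denoting Euler's function, the number of accepted pairs is at least
\[
\Big(\frac n2\Big)^4\sum_{k\le n/2}\varphi(k)\Big\lfloor\frac n{2k}\Big\rfloor^2=\Omega(n^6\log n).
\]
There are $q^3(q+1)$ ordered test pairs in all, so $\acc(T)=\Omega((\log q)/q)$.
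\end{proof}

\subsection{Fields with a proper subfield}

\begin{proof}[Proof of Theorem~\ref{thm:tight}(b)]
Let $\mathrm{Tr}(x)=x+x^r+\dots+x^{q/r}$, and let $L(x)=x^{q/r}-\mathrm{Tr}(x)$, which has degree $q/r^2$. Give the line $y=sx+c$ the entry $s^{q/r}L(x)+c^{q/r}$. At a point with $\mathrm{Tr}(x)=0$, this entry takes the value $y^{q/r}$, whatever the slope. Hence
\[
\acc(T)\ge\frac1r\cdot\frac{q-1}{q+1}\ge\frac1{2r}.
\]

Let $g$ have degree at most $d<q/r$, and fix distinct $x_1,x_2$ of trace zero. Each equation $g(x_i,y)=y^{q/r}$ has at most $q/r$ solutions. A line $y=sx+c$ is determined by its points over $x_1$ and $x_2$. So $g$ matches at most $q^2/r^2+q\le2q^2/r^2$ lines.
\end{proof}

\subsection{Further discussion}\label{sec:discussion}
Theorem~\ref{thm:tight}(a) has $d=1$. For large $d$ over a prime field, we only know that the threshold is at least of order $\rho$.

\begin{example}
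Let $h(x)$ have degree $d$ and $d$ distinct roots, and give the line $y=sx+c$ the entry $s\,h(x)$. Then $\acc(T)\ge\rho$. Two such lines of different slopes can match the same polynomial only if they meet over a root of $h$. Once two of them are fixed, at most $d^2$ further matching lines meet both at distinct points. It follows that $\agr(T)\le\rho^2+4/q$, which is $o(\rho)$ when $d$ and $q/d$ tend to infinity.
\end{example}

For such $d$, Theorem~\ref{thm:prime} therefore determines the threshold only up to the factor $\log(2/\rho)$.

\begin{question}
Let $c>0$ be fixed. Is the soundness threshold $O_c(d/q)$ when $q$ is prime and $d\ge q^c$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AS03}
S.~Arora and M.~Sudan, \emph{Improved low-degree testing and its applications}, Combinatorica \textbf{23} (2003), 365--426.

\bibitem{BDN17}
A.~Bhangale, I.~Dinur, and I.~Livni Navon, \emph{Cube vs.\ cube low degree test}, ITCS 2017, arXiv:1612.07491.

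\bibitem{BR25}
A.~Bhangale and S.~Richelson, \emph{Plane vs.\ plane low degree test}, ECCC TR25-126, 2025.

\bibitem{CY23}
T.-W. Chao and H.-H.~H. Yu, \emph{Tight bound and structural theorem for joints}, arXiv:2307.15380.

\bibitem{DKTZ26}
Q.~Dao, S.~D. Kominers, J.~Thaler, and K.~Z. Zheng, \emph{Cube-root soundness is optimal for the line--versus--point test}, ECCC TR26-147, revision 6, November 2026.

\bibitem{DKSS13}
Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{FS95}
K.~Friedl and M.~Sudan, \emph{Some improvements to total degree tests}, Proc.\ 3rd Israel Symposium on Theory of Computing and Systems, 1995, 190--198.

\bibitem{Fulton}
W.~Fulton, \emph{Algebraic curves}, W.~A. Benjamin, 1969.

\bibitem{GS99}
V.~Guruswami and M.~Sudan, \emph{Improved decoding of Reed--Solomon and algebraic-geometry codes}, IEEE Trans. Inform. Theory \textbf{45} (1999), 1757--1767.

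\bibitem{GK10}
L.~Guth and N.~H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. \textbf{225} (2010), 2828--2839.

\bibitem{GK15}
L.~Guth and N.~H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. (2) \textbf{181} (2015), 155--190.

\bibitem{HKSS24}
P.~Harsha, M.~Kumar, R.~Saptharishi, and M.~Sudan, \emph{An improved line-point low-degree test}, FOCS 2024, arXiv:2311.12752.

\bibitem{KTZ26}
S.~D. Kominers, J.~Thaler, and K.~Z. Zheng, \emph{Improved soundness for the line--versus--point test}, ECCC TR26-147, original version, 2026.

\bibitem{MZ23}
D.~Minzer and K.~Zheng, \emph{Approaching the soundness barrier: a near optimal analysis of the cube versus cube test}, SODA 2023, arXiv:2211.09341.

\bibitem{PS94}
A.~Polishchuk and D.~A. Spielman, \emph{Nearly-linear size holographic proofs}, STOC 1994, 194--203.

\bibitem{RS97}
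R.~Raz and S.~Safra, \emph{A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP}, STOC 1997, 475--484.

\bibitem{RS96}
R.~Rubinfeld and M.~Sudan, \emph{Robust characterizations of polynomials with applications to program testing}, SIAM J. Comput. \textbf{25} (1996), 252--271.

\bibitem{SV86}
K.-O. St\"ohr and J.~F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. (3) \textbf{52} (1986), 1--19.

\bibitem{STV01}
M.~Sudan, L.~Trevisan, and S.~Vadhan, \emph{Pseudorandom generators without the XOR lemma}, J. Comput. System Sci. \textbf{62} (2001), 236--266.

\end{thebibliography}
\end{document}
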